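\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage{amssymb,mathrsfs,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{case}[thm]{Case}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
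\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Selmer groups and random presentations]{The distribution of $\ell^{\infty}$-Selmer groups in twist families via random presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Smith's theorem on the distribution of $\ell^\infty$-Selmer groups in twist families of Galois modules over number fields, in its full generality. The higher Selmer groups are controlled by lifting Frobenius elements at random to a free group and applying the Cauchy--Schwarz inequality. The error term improves from $\exp(-c(\log\log\log H)^{1/2})$ to $(\log\log H)^{-c}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the two-part paper \cite{Smi1,Smi2}, Smith found the distribution of $\ell^\infty$-Selmer groups in the twist family of a Galois module $N$ over a number field. His main result \cite[Theorem 2.14]{Smi2} says that the successive Selmer ranks of a random twist follow a Markov chain defined by kernels of random matrices. It applies to quadratic twists of most elliptic curves and to class groups of cyclic extensions \cite[Section 3]{Smi2}.

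The goal of this paper is to prove this theorem by a much shorter route. The result is Theorem \ref{thm:main}. It has Smith's hypotheses and a smaller error term, and its proof uses no result from \cite{Smi1,Smi2}. The main external inputs are Poitou--Tate duality, the Selberg--Delange method, and an effective Chebotarev density theorem.

Versions of Smith's method have been developed for class groups of cyclic fields \cite{KP} and over function fields \cite{KPS}. For the first Cassels--Tate pairing in cubic twist families, Koymans and Smith \cite{KS} use a trilinear large sieve instead. We know of no previous proof of the general theorem besides Smith's.

\subsection{Our method}
As in \cite{Smi2}, we cut the family into grids $X=\prod_s X_s$, where each $X_s$ is a set of primes. The difficulty is that the $k^{\text{th}}$ Cassels--Tate pairing lives on the kernels of the earlier pairings, so it is not a function on the whole grid. Smith deals with this by passing to subgrids, constructing governing expansions on them, and applying a combinatorial equidistribution argument.

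We instead present the relevant Galois group as a quotient of a free profinite group $\cF$, with one generator for the inertia at each prime of the grid. A cocycle on $\cF$ may be given arbitrary values on the generators, so it exists for every twist. Its value at a lift of a Frobenius element is then a function on all of $X$. The earlier pairings are determined by sums of functions of at most $k+1$ coordinates, while the $k^{\text{th}}$ pairing has terms involving $k+2$ coordinates. Applying the Cauchy--Schwarz inequality $k+1$ times removes everything but one of these terms.

The remaining term is a function on $\cF$ that oscillates under an iterated commutator. It need not descend to the Galois group, and we never ask whether it does. We choose the lifts of Frobenius elements \emph{at random}. If the Frobenius elements are equidistributed in a Galois group, their random lifts are equidistributed in any finite group mapping onto it. This gives the cancellation we need.

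The same estimate replaces the theory of symbols and the large sieve in the treatment of the fixed point Selmer group. Here we use the moment method of Heath-Brown \cite{HB}, Fouvry--Kl\"uners \cite{FK}, and Kane \cite{Kane}. Restricting to well-distributed vectors, as Wood \cite{Wood} does for random matrices, keeps the case analysis short.

Several other ideas are borrowed. From Smith we take the grids, the observation that $N^\chi[\omega^k]$ behaves polynomially in $\chi$, the choice of indices in Proposition \ref{prop:step}, the character sum \eqref{eq:Xi} with its cancellation condition \eqref{eq:linked}, the argument for Proposition \ref{prop:cofav}, and the use of Gauss sums and theta groups in Proposition \ref{prop:moments}. Presentations by inertia generators and tame relations are due to Koch \cite{Koch}. Our cocycle values are Fox derivatives, which Morishita \cite{Mor} used to define Milnor invariants of primes. Low-degree functions on cubes of twists also appear, for a different purpose, in \cite{BT}. Section \ref{sec:pairings} is an account of known material \cite{PS,PR,KMR,MS}. What we believe to be new is the use of random lifts together with the Cauchy--Schwarz inequality.

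\subsection{An overview of this paper}
Section \ref{sec:results} states the theorem. Section \ref{sec:pairings} sets up the pairings, and Section \ref{sec:grid} reduces the problem to a single grid. Section \ref{sec:pres} introduces the random presentation, and Section \ref{sec:ign} derives two character sum estimates from it. The first is used for fixed point Selmer groups in Section \ref{sec:moments}. The second is used for higher Selmer groups in Section \ref{sec:higher}.

\section{Main results}
\label{sec:results}
The definitions in this section are Smith's. We write $B^\sigma$ and $B_\sigma$ for invariants and coinvariants, $B^\vee$ for the Cartier dual of a finite module, and $\Nm p$ for the norm of a prime.

\begin{notat}
Fix a number field $F$, a prime $\ell$, and a root of unity $\xi\in\overline{\QQ}_\ell$ whose order $q>1$ is a power of $\ell$. Take $\omega=\xi-1$, $\FF=\langle\xi\rangle$, and $F_1=F(\mu_q)$.

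Fix a \emph{twistable module} $N$, that is, a nonzero discrete $\Z_\ell[\xi][G_F]$-module whose underlying group is a finite power of $\QQ_\ell/\Z_\ell$. Fix a finite set $\V_0$ of places that contains those over $\ell$ and $\infty$ and outside which $N$ is unramified. For a character $\chi\colon G_F\to\FF$, the twist $N^\chi$ is $N$ with $g$ acting as $\chi(g)g$. Thus $N^\chi[\omega]=N[\omega]$.

For each $v\in\V_0$ and each $\chi\colon G_v\to\FF$, fix a divisible $\Z_\ell[\xi]$-submodule $W_v(\chi)$ of $H^1(G_v,N^\chi)$. For $v\notin\V_0$, take $W_v(\chi)$ to be the unramified subgroup if $\chi$ is unramified and $0$ otherwise. The preimages $W_{v,k}(\chi)\subseteq H^1(G_v,N^\chi[\omega^k])$ are the local conditions defining $\Sel^{\omega^k}N^\chi$.

Take $\delta_\chi$ to be the connecting map for $0\to N[\omega]\to N^\chi[\omega^2]\xrightarrow{\omega}N[\omega]\to0$, and call the elements of $\delta_\chi H^0(G_F,N[\omega])$ \emph{torsion classes}. We set
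\[V_k=\omega^{k-1}\Sel^{\omega^k}N^\chi\big/\{\text{torsion classes}\},\qquad r_{\omega^k}(N^\chi)=\dim V_k.\]

Writing $T$ for the Tate module of $N$, the dual twistable module is $N^\vee=\Hom(T,\mu_{\ell^\infty})$, with $\xi$ acting by precomposition with $\xi^{-1}$. Then $(N^\vee)^\chi[\omega^k]$ is the Cartier dual of $N^\chi[\omega^k]\cong T^\chi/\omega^kT^\chi$. The conditions $W_{v,1}(\chi)^\perp$ define $\Sel^\omega(N^\vee)^\chi$, and $V_1^\vee$ denotes its quotient by its torsion classes.
\end{notat}

\begin{defn}
A character $\chi$ is \emph{admissible} if $\chi(I_p)$ is trivial or all of $\FF$ for each $p\notin\V_0$. Take $\mathfrak h(\chi)$ to be the product of the primes outside $\V_0$ where $\chi$ ramifies, and take $\XX(H)$ to be the set of admissible $\chi$ with $\Nm\mathfrak h(\chi)\le H$.

For a $G_F$-submodule $Q$ of $N[\omega]$ and $\sigma\in G_{F_1}$, set
\[f_Q(\sigma)=\dim N[\omega]^\sigma-\dim (N/Q)[\omega]^\sigma.\]
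The twist $\chi$ is \emph{favored} if $\sum_{p\mid\mathfrak h(\chi)}f_Q(\Frob p)\ge0$ for all $Q$. This says that every Tamagawa ratio is at most $1$. The module $N$ is \emph{potentially favored} if the proportion of favored twists in $\XX(H)$ has a positive limit. It is \emph{uncofavored} if $f_Q$ vanishes identically only for $Q=0$ and $Q=N[\omega]$.

Fix \emph{local twists} $(\chi_v)_{v\in\V_0}$, and take $\XX^{\mathrm{fav}}(H,(\chi_v)_v)$ to be the set of favored twists in $\XX(H)$ with these restrictions. We assume that some admissible twist has these restrictions, since otherwise there is nothing to count. We set
\[u=\sum_{v\in\V_0}\big(\dim W_{v,1}(\chi_v)-\dim H^0(G_v,N[\omega])\big).\]
\end{defn}

\begin{defn}
For $\sigma\in G_{F_1}$, define $\delta_\sigma\colon N[\omega]^\sigma\to N[\omega]_\sigma$ by $\delta_\sigma m=(\sigma-1)\omega^{-1}m$. An equivariant map between the $\omega$-torsion of two twistable modules \emph{commutes with the connecting maps} if it commutes with every $\delta_\sigma$.

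A class in $H^1(G_F,N[\omega])$ or $H^1(G_F,N^\vee[\omega])$ is \emph{universal} if it satisfies the local conditions for $\chi_v$ at each $v\in\V_0$ and vanishes on the closed subgroup generated by each $\sigma\in G_{F_1}$.
\end{defn}

In both of the following cases, we assume that $N$ is potentially favored and uncofavored, that every automorphism of $N[\omega]$ commuting with the connecting maps lies in $\FF_\ell^\times$, and that there are no nonzero universal classes.

\begin{case}
In the \emph{non-self-dual case}, no isomorphism $N[\omega]\to N^\vee[\omega]$ commutes with the connecting maps. Here $P(j\,|\,i)$ denotes the probability that a uniformly random $(i-u)\times i$ matrix over $\FF_\ell$ has a $j$-dimensional kernel, taken to be $0$ if $i<u$. We set $P(j\,|\,\infty)=\lim_i P(j\,|\,i)$.
\end{case}

\begin{case}
In the \emph{alternating case}, $q=2$ and there is a perfect alternating equivariant pairing $\nu\colon T\times T\to\Z_2(1)$ under which each $W_{v,k}(\chi)$ with $v\in\V_0$ is its own orthogonal complement. We use $\nu$ to identify $N^\vee$ with $N$. Here $P(j\,|\,i)$ denotes the probability that a uniformly random alternating $i\times i$ matrix over $\FF_2$ has a $j$-dimensional kernel.

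Take $\varepsilon(\sigma)=\dim N[2]^\sigma \bmod 2$. If $\varepsilon$ is a homomorphism on $G_F$, then $r_\omega(N^\chi)$ has a fixed parity $b_0$ for the twists in our family with $\mathfrak h(\chi)\ne1$ (Proposition \ref{prop:alt}), and we set $P(j\,|\,\infty)=\lim_iP(j\,|\,2i+b_0)$. Otherwise, we set $P(j\,|\,\infty)=\frac12\lim_iP(j\,|\,2i+j)$.
\end{case}

\begin{thm}
\label{thm:main}
Suppose $N$ and $(\chi_v)_v$ are in the non-self-dual case or the alternating case. Take $P_{\le H}(r_1,r_2,\dots)$ to be the proportion of $\chi\in\XX^{\mathrm{fav}}(H,(\chi_v)_v)$ with $r_{\omega^k}(N^\chi)=r_k$ for all $k\ge1$. There are $c,C>0$ depending only on $N$, $\V_0$, and $F$ such that, for $H>C$,
\[\sum_{r_1\ge r_2\ge\cdots}\Big|P_{\le H}(r_1,r_2,\dots)-P(r_1\,|\,\infty)\prod_{k\ge1}P(r_{k+1}\,|\,r_k)\Big|\le(\log\log H)^{-c}.\]
\end{thm}

The right hand side is at most $\exp(-c(\log\log\log H)^{1/2})$ for large $H$, so this contains \cite[Theorem 2.14]{Smi2}. From now on we assume the hypotheses of the theorem. The constants $c$, $C$ and all implied constants may depend on the fixed data, and $H$ is sufficiently large.

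\section{Local conditions and Cassels--Tate pairings}
\label{sec:pairings}

\subsection{Duality}
We write roots of unity additively and take $\langle\phi,\psi\rangle_v=\inv_v(\phi\cup\psi)$. \emph{Reciprocity} is the fact that the local invariants of a global Brauer class sum to zero. For a finite set $\Sigma\supseteq\V_0$, take $G_\Sigma$ to be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$.

We use three standard forms of Poitou--Tate duality \cite[Theorem I.4.10]{Milne}, \cite[(8.7.9)]{NSW}. Here $B$ is a finite $G_\Sigma$-module of $\ell$-power order, and $L_v\subseteq L'_v$ are local conditions for $B$, unramified at almost all places.
\begin{itemize}
\item[(D1)] The image of $\Sel(B,L')$ in $\bigoplus_vL'_v/L_v$ is the annihilator of $\Sel(B^\vee,L^\perp)$.
\item[(D2)] The kernels of localization at $\Sigma$ on $H^2(G_\Sigma,B)$ and $H^1(G_\Sigma,B^\vee)$ are dual.
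\item[(D3)] $\displaystyle\frac{\#\Sel(B,L)}{\#\Sel(B^\vee,L^\perp)}=\frac{\#H^0(G_F,B)}{\#H^0(G_F,B^\vee)}\prod_v\frac{\#L_v}{\#H^0(G_v,B)}$.
\end{itemize}

\begin{notat}
\label{not:V}
The kernel of localization at $\Sigma$ on $H^1(G_\Sigma,B)$ is finite and shrinks as $\Sigma$ grows. So we may fix a finite set $\V\supseteq\V_0$ such that, for $B\in\{N[\omega],N^\vee[\omega],\FF_\ell,\mu_q\}$, a class in $H^1(G_\V,B)$ that vanishes at each place of $\V$ vanishes at every place. For the first two modules such a class is universal by the Chebotarev density theorem, and hence is zero. By (D2),
\begin{equation}
\label{eq:sha}
H^2(G_\Sigma,B)\hookrightarrow\bigoplus_{v\in\Sigma}H^2(G_v,B)\quad\text{for }\Sigma\supseteq\V\text{ and }B\in\{N[\omega],N^\vee[\omega]\}.
\end{equation}

Fix a finite Galois extension $K/F$, unramified outside $\V$, such that $G_K$ acts trivially on $\mu_q$, $N[\omega^2]$, and $N^\vee[\omega^2]$, and such that every class in $H^1(G_\V,\mu_q)$ vanishes on $G_K$. Take $G_1=\Gal(K/F_1)$. A \emph{class of $G_1$} is a conjugacy class of $\Gal(K/F)$ contained in $G_1$. Take $\mathscr P$ to be the set of primes $p\notin\V$ with $\Nm p\equiv1 \bmod q$.
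\end{notat}

\begin{prop}
\label{prop:levels}
For $j\le k$, multiplication by $\omega^{k-j}$ maps $W_{v,k}$ onto $W_{v,j}$. A class in $H^1(G_v,(N^\vee)^\chi[\omega^j])$ that dies in $H^1(G_v,(N^\vee)^\chi)$ is orthogonal to $W_{v,j}$.
\end{prop}
\begin{proof}
The group $W_{v,k}$ is an extension of $W_v[\omega^k]$ by $H^0(G_v,N^\chi)/\omega^k$, and the map is surjective on both ends since $W_v$ is divisible. A class as in the second claim dies at some finite level $k$. The inclusion of level $j$ in level $k$ is dual to $\omega^{k-j}$, so the second claim follows from the first.
\end{proof}

\subsection{Explicit local conditions}
Take $p\notin\V_0$ with $\Nm p\equiv1\bmod q$. Choose a Frobenius element $y\in G_p$ and an element $t\in I_p$ generating tame inertia. For an unramified module $B$ killed by $q$, evaluation at $y$ identifies $H^1_{\mathrm{ur}}(G_p,B)$ with $B_y$, and evaluation at $t$ identifies the quotient of $H^1(G_p,B)$ by this subgroup with $B^y$. There is an isomorphism $\lambda_t\colon\mu_q\to\frac1q\Z/\Z$, not depending on $B$, such that
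\begin{equation}
\label{eq:tame}
\langle\phi,\psi\rangle_p=-\langle\psi,\phi\rangle_p=\lambda_t\big(\psi(t)\cdot\phi(y)\big)\quad\text{for unramified }\phi.
\end{equation}
Indeed, unramified classes pair trivially, so functoriality for the map $\Z/q\to B^\vee$ sending $1$ to $\psi(t)$ reduces this to local duality for $B=\mu_q$.

Suppose $\chi(t)=\xi$, and write $\bar\chi$ for $\log_\xi\chi$ modulo $\ell$. Then $H^0(G_p,N^\chi)=N[\omega]^y$, so $W_{p,1}$ consists of the classes $\delta_\chi m$ with $m\in N[\omega]^y$. These satisfy
\begin{equation}
\label{eq:delta}
(\delta_\chi m)(t)=m,\qquad(\delta_\chi m)(y)=\bar\chi(y)m+\delta_ym.
\end{equation}
In particular, $W_{p,1}$ is a complement to the unramified subgroup. By Proposition \ref{prop:levels} and a dimension count, $W_{p,1}^\perp$ has the same description in terms of $N^\vee$.

It follows that a map commutes with the connecting maps exactly when it respects these local conditions for all such $p$ and $\chi$. This property is therefore preserved by transposition. It also follows, using (D3), that
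\begin{equation}
\label{eq:u}
\dim V_1-\dim V_1^\vee=u
\end{equation}
for each twist in our family with $\mathfrak h(\chi)\ne1$. In the alternating case, this forces $u=0$.

\subsection{The pairings}
We write $\iota$ for the map on cohomology induced by the inclusion of $N[\omega]$ in $N^\chi[\omega^{k+1}]$.

\begin{prop}
\label{prop:CT}
Take $\chi$ to be admissible and unramified outside $\Sigma\supseteq\V$. Every $\phi\in\Sel^{\omega^k}N^\chi$ equals $\omega\tilde\phi$ for some $\tilde\phi\in H^1(G_\Sigma,N^\chi[\omega^{k+1}])$. For any such $\tilde\phi$, there are $d_v\in H^1(G_v,N[\omega])$ with $\tilde\phi-\iota d_v\in W_{v,k+1}$. There are subspaces $V_1^\vee\supseteq V_2^\vee\supseteq\cdots$ such that
\[C_k(\omega^k\tilde\phi,\psi)=\sum_{v\in\Sigma}\langle d_v,\psi\rangle_v\]
defines a pairing $V_k\times V_k^\vee\to\frac1\ell\Z/\Z$ with kernels $V_{k+1}$ and $V_{k+1}^\vee$.
\end{prop}
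\begin{proof}
By Proposition \ref{prop:levels}, $\phi$ lifts to each $W_{v,k+1}$. So the obstruction to a global lift vanishes by \eqref{eq:sha}, and the $d_v$ exist. They are determined modulo the $W_{v,1}$ and a global class. The sum therefore defines a pairing $c_k(\phi,\psi)$ on $\Sel^{\omega^k}N^\chi\times\Sel^\omega(N^\vee)^\chi$. By (D1), its left kernel is $\omega\Sel^{\omega^{k+1}}N^\chi$.

A torsion class $\psi$ is the image, under the dual of $\iota$, of a global class $\tilde\psi$ that dies in $H^1(G_\Sigma,(N^\vee)^\chi)$. By Proposition \ref{prop:levels}, $\langle d_v,\psi\rangle_v=\langle\tilde\phi,\tilde\psi\rangle_v$, so $c_k(\phi,\psi)=0$ by reciprocity. Define $V_{k+1}^\vee$ to be the right kernel of $c_k$ modulo torsion classes.

The kernel of $\omega^{k-1}\colon\Sel^{\omega^k}N^\chi\to\Sel^\omega N^\chi$ is the image of $\Sel^{\omega^{k-1}}N^\chi$, and $c_k$ restricts there to $c_{k-1}$. So $c_k$ induces $C_k$, with right kernel $V^\vee_{k+1}$. A class $\phi$ is orthogonal to $V_k^\vee$ exactly when $c_k(\phi,\cdot)=c_{k-1}(\phi',\cdot)$ for some $\phi'$, that is, when some $\phi-\phi'$ lifts to $\Sel^{\omega^{k+1}}N^\chi$. So the left kernel is $V_{k+1}$.
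\end{proof}

\begin{prop}
\label{prop:alt}
In the alternating case, we have the following.
\begin{enumerate}
\item There are quadratic maps $\bq_v\colon H^1(G_v,N[2])\to\QQ/\Z$ with polar form $\langle\,,\,\rangle_v$ that vanish on $W_{v,1}(\chi)$ for every $\chi$ and sum to zero on global classes.
\item For all $k$, we have $V_k^\vee=V_k$, and $C_k$ is alternating.
\item Among the twists with the given local twists and with $\mathfrak h(\chi)\ne1$, the parity of $r_\omega(N^\chi)+\sum_{p\mid\mathfrak h(\chi)}\varepsilon(\Frob p)$ is constant. If $\varepsilon$ is a homomorphism, the parity of $r_\omega(N^\chi)$ is constant.
\end{enumerate}
\end{prop}
\begin{proof}
Identify $\mu_{2^\infty}$ with $\QQ_2(1)/\Z_2(1)$. For $k\ge1$, give $T^\chi\times\mu_{2^\infty}$ the group law
\[(a,\alpha)(b,\beta)=\big(a+b,\ \alpha+\beta+2^{-k-1}\nu(a,b)\big),\]
and take $\mathcal H_k$ to be its quotient by the central subgroup $2^kT\times0$. This is a central extension of $N^\chi[2^k]\cong T^\chi/2^k$ with commutator pairing $2^{-k}\nu$. Its connecting map $q_k$ from $H^1(N^\chi[2^k])$ to $H^2(\mu_{2^\infty})$ thus satisfies $q_k(x+x')-q_k(x)-q_k(x')=-x\cup x'$ \cite[Proposition 2.9]{PR}.

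The map $a\mapsto(a,0)$ from $T^\chi/2^{k+1}$ to $\mathcal H_k$ is well defined and equivariant. Using it to lift cocycles, we find $q_k(x)=\tilde x\cup\tilde x$ whenever $x$ lifts to a class $\tilde x$ of level $k+1$. Every $W_{v,k+1}$ is isotropic; at the primes dividing $\mathfrak h(\chi)$ this follows from Proposition \ref{prop:levels}. So $q_k$ vanishes on every $W_{v,k}$. Since $-1$ acts trivially on $\mathcal H_1$, the map $q_1$ does not depend on $\chi$, and $\bq_v=\inv_v\circ\,q_1$ gives (1).

The preimage of $N[2]$ in $\mathcal H_{k+1}$ is abelian, and $-1$ acts trivially on it. It is therefore an extension of $G_F$-modules that does not depend on $\chi$. Taking $\kappa\in H^1(G_F,N[2]^\vee)$ to be its class, we have $q_{k+1}(\iota x)=x\cup\kappa$. As $\iota W_{v,1}\subseteq W_{v,k+1}$, the class $\kappa$ lies in $W_{v,1}(\chi)^\perp=W_{v,1}(\chi)$ for every $v$ and every local character $\chi$. Using both a ramified and an unramified character shows that $\kappa$ vanishes at each $v\notin\V_0$. So $\kappa$ is universal, and hence is zero. In the notation of Proposition \ref{prop:CT}, reciprocity now gives
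\[0=\sum_v\inv_vq_{k+1}(\tilde\phi)=\sum_v\langle\iota d_v,\tilde\phi-\iota d_v\rangle_v=\sum_v\langle d_v,\omega^k\tilde\phi\rangle_v.\]
Part (2) follows by induction on $k$.

For (3), consider the quadratic space $\bigoplus_{p\mid\mathfrak h(\chi)}H^1(G_p,N[2])$. The subspaces $\bigoplus W_{p,1}$ and $\bigoplus H^1_{\mathrm{ur}}$ are complementary Lagrangians. By (D1) and (1), the image of the Selmer group relaxed at these primes is a third Lagrangian. For any three Lagrangians, the dimensions of the pairwise intersections sum to half the dimension of the space modulo $2$ \cite[Proposition 2.4]{KMR}. So $\dim\Sel^\omega N^\chi+\sum_p\varepsilon(\Frob p)$ has the parity of the dimension of the Selmer group with unramified conditions outside $\V_0$, and this group depends only on $(\chi_v)_v$. If $\varepsilon$ is a homomorphism, reciprocity for $\varepsilon\cup\chi$ shows that $\sum_p\varepsilon(\Frob p)$ also depends only on $(\chi_v)_v$.
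\end{proof}

\section{Gridding}
\label{sec:grid}

\begin{notat}
Take
\[n=\log\log H,\qquad w=n^{1/100},\qquad e(z)=\exp(2\pi iz).\]
A quantity is \emph{negligible} if it is $O_B(\exp(-n^B))$ for every $B>0$. This property survives multiplication by $\exp(n^{O(1)})$ and the extraction of $n^{\text{th}}$ roots. The symbol $\EE$ denotes an average.

A \emph{cell} is an interval $(Y,(1+n^{-3})Y]$ with $Y=(1+n^{-3})^i\exp(e^w)$ for some integer $i\ge0$. A prime is \emph{small} if its norm is at most $\exp(e^w)$. A \emph{prime character} at $p\in\mathscr P$ is a character $G_{\V\cup\{p\}}\to\FF$ mapping $I_p$ onto $\FF$.
\end{notat}

\subsection{Grids of twists}
\begin{defn}
\label{def:grid}
Choose a finite set $S$, and choose distinct cells with left endpoints $Y_s$ and elements $\sigma_s\in G_1$ for $s\in S$. Take $X_s$ to be the set of all primes with norm in the $s^{\text{th}}$ cell and Frobenius conjugate to $\sigma_s$. Choose a prime character $\chi_p$ at each $p\in\bigcup_sX_s$. Finally, choose a set $\V_1$ of at most $w^2$ places, consisting of $\V$ and small primes, and choose $\chi_0\colon G_{\V_1}\to\FF$. We call $X=\prod_sX_s$ a \emph{grid}, and we attach to $x\in X$ the twist $\chi_x=\chi_0\prod_s\chi_{x_s}$.

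Take $\eta_s=\log\log Y_s$. Two indices $s,s'$ are \emph{near} if $|\eta_s-\eta_{s'}|\le w$ and \emph{far} otherwise. Take $S^-$ and $S^+$ to be the $\lfloor\#S/3\rfloor$ indices with the smallest and the largest $\eta_s$. The grid is \emph{good} if
\begin{enumerate}
\item $n/3\le\#S\le Cn$, and each index is near at most $w^2$ indices;
\item each class of $G_1$ contains at least $cn$ of the $\sigma_s$ with $s\in S^-$, and likewise for $S^+$;
\item every $\chi_x$ lies in $\XX^{\mathrm{fav}}(H,(\chi_v)_v)$; and
\item $\sum_sf_Q(\sigma_s)\ge n^{1/3}$ for every submodule $Q$ of $N[\omega]$ other than $0$ and $N[\omega]$.
\end{enumerate}
By (1), each index in $S^-$ is far from each index in $S^+$.
\end{defn}

\begin{prop}
\label{prop:gridding}
The uniform measure on $\XX^{\mathrm{fav}}(H,(\chi_v)_v)$ is within $O(n^{-1/6})$ in total variation of a convex combination of uniform measures on good grids. In the alternating case, if $\varepsilon$ is not a homomorphism, then $r_\omega(N^\chi)$ is even for a proportion $\frac12+O(n^{-1/6})$ of this set.
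\end{prop}
\begin{proof}
\emph{Prime characters.} By (D1) and \eqref{eq:tame}, there is a prime character $\theta$ at $p$ with $\theta(t)=\xi$ and with given restrictions $(\theta_v)_{v\in\V}$ exactly when
\begin{equation}
\label{eq:primechar}
\sum_{v\in\V}\langle\alpha,\theta_v\rangle_v=-\lambda_t(\alpha(y))\quad\text{for all }\alpha\in H^1(G_\V,\mu_q).
\end{equation}
These equations are solvable by the choice of $\V$. The $\varphi(q)$ possible restrictions of $\theta$ to $I_p$ correspond to the $\varphi(q)$ isomorphisms $\lambda_t$, and $\alpha(y)$ depends only on the image of $y$ in $G_1$. So we may list the prime characters at $p$ as $\chi_{p,j}$, with $j$ in a fixed finite set, in such a way that the restrictions of $\chi_{p,j}$ at $\V$ depend only on $j$ and the Frobenius class of $p$.

\emph{A product measure.} Take $\XX'(H)$ to be the set of characters that are admissible outside $\V$ and for which the product $\mathfrak h'$ of the ramified primes outside $\V$ has norm at most $H$. Write $j(\chi)$ for the number of these primes. For $z\in\{\frac12,1\}$, the product $\prod_{p\in\mathscr P}(1+z\varphi(q)\Nm p^{-s})$ equals $\zeta_{F_1}(s)^{z\kappa}$ times an Euler product converging absolutely for $\operatorname{Re}s>\frac12$, where $\kappa=\varphi(q)/[F_1:F]\ge1$. The Selberg--Delange method \cite[Chapter II.5]{Ten} gives
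\begin{equation}
\label{eq:SD}
\sum_{\chi\in\XX'(H)}z^{j(\chi)}=c_zH(\log H)^{z\kappa-1}\big(1+O(1/\log H)\big)
\end{equation}
with $c_z>0$. Choose $\chi$ uniformly from $\XX'(H)$. Since $\kappa\ge1$, a product $\mathfrak d$ of $i$ distinct primes divides $\mathfrak h'$ with probability $O(\varphi(q)^i/\Nm\mathfrak d)$. So, if $j_Z$ counts the prime factors of $\mathfrak h'$ in a set $Z$, then $\EE\,2^{j_Z}\ll\exp(\varphi(q)\sum_{p\in Z}1/\Nm p)$. Also $\EE\,2^{-j(\chi)}\ll e^{-n/2}$. By Mertens' theorem and Markov's inequality, the following hold with probability $1-O(1/n)$: we have $n/2\le j(\chi)\le Cn$, at most $w^2/2$ prime factors are small, and at most $w^2$ have $\log\log\Nm p$ in any interval of length $3w$.

The sum of $1/\Nm p$ over a cell is $O(n^{-3})$, so two prime factors share a cell with probability $O(n^{-2})$. Take $\mathscr E$ to be the finite set of norms of squarefree products of primes in $\V\setminus\V_0$. By \eqref{eq:SD}, the probability that $\Nm\mathfrak h'$ is within a factor $(1+n^{-3})^{Cn}$ of some $H/E$ with $E\in\mathscr E$ is also $O(n^{-2})$.

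Now condition on the restrictions of $\chi$ to inertia at the small primes outside $\V$ and on the cells of the other prime factors. Outside probability $O(1/n)$, these cells are distinct, condition (1) holds, and the conditioning decides each inequality $\Nm\mathfrak h'\le H/E$. Then $\chi$ is distributed as $\chi_0\prod_s\chi_{p_s,j_s}$, where $\chi_0$ is fixed and the $p_s$ and $j_s$ are independent and uniform, with $p_s$ a prime of $\mathscr P$ in the $s^{\text{th}}$ cell. By the Chebotarev density theorem (Theorem \ref{thm:cheb} below), the Frobenius $\sigma_s$ of $p_s$ lies in each class of $G_1$ with probability at least $c$. So (2) fails with probability $O(e^{-cn})$ by Hoeffding's inequality. Since $N$ is uncofavored, each $f_Q$ in (4) is either nonconstant or a nonzero constant. The Berry--Esseen theorem then shows that
\begin{equation}
\label{eq:margin}
\Big|\sum_sf_Q(\sigma_s)\Big|\ge n^{1/3}\quad\text{for all }Q\ne0,N[\omega]
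\end{equation}
with probability $1-O(n^{-1/6})$.

Conditioning further on the $j_s$ and the classes of the $\sigma_s$ gives the uniform measure on a grid. This grid is either contained in $\XX^{\mathrm{fav}}(H,(\chi_v)_v)$ or disjoint from it. In the first case \eqref{eq:margin} implies (4), since $\V_1$ contributes $O(w^2)$ to the sums defining favored twists. It remains to show that our family has positive density in $\XX'(H)$ and to treat parity.

\emph{Local twists and parity.} Define the \emph{label} of $\chi$ to be the tuple of its restrictions at $\V$, together with $\sum_{p\mid\mathfrak h'}\varepsilon(\Frob p)$ in the alternating case. All labels lie in the finite group $\mathscr B$ generated by the labels of prime characters, since any character of $G_\V$ is a ratio of two prime characters. The label of $\chi_{p_s,j_s}$ equals each of these generators with probability at least $c$. One generator is trivial, by \eqref{eq:primechar} with $y\in G_K$. So, if $S_0$ is a set of $\lceil w\rceil$ indices, the sum of the labels over $S_0$ is uniform on $\mathscr B$ up to $O(e^{-cw})$. When \eqref{eq:margin} holds, the signs of the sums $\sum_{s\notin S_0}f_Q(\sigma_s)$ decide whether $\chi$ is favored. (If $\chi$ is not admissible, we use only the primes dividing $\mathfrak h'$ to define this.) Hence
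\begin{equation}
\label{eq:indep}
\Pr(\chi\text{ is favored and has label }\beta)=\frac{\Pr(\chi\text{ is favored})}{\#\mathscr B}+O(n^{-1/6})\quad\text{for }\beta\in\mathscr B.
\end{equation}
The twists with trivial label lie in $\XX(H)$, so $\#\XX(H)\gg\#\XX'(H)$. As $N$ is potentially favored, $\Pr(\chi\text{ is favored})\gg1$.

Our family is a finite disjoint union of sets, each consisting of the favored twists in some $\XX'(H/E)$ with prescribed restrictions at $\V$. Since some admissible twist has the local twists $(\chi_v)_v$, at least one of these sets has positive density by \eqref{eq:indep}.

Finally, suppose $q=2$ and $\varepsilon(\sigma)+\varepsilon(\sigma')\ne\varepsilon(\sigma\sigma')$. The product of solutions to \eqref{eq:primechar} for $\sigma$ and $\sigma'$ is a solution for $\sigma\sigma'$. So $\mathscr B$ contains the label that is trivial at $\V$ and has last coordinate $1$. The claim about parity follows from \eqref{eq:indep} and Proposition \ref{prop:alt}.
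\end{proof}

For the rest of the paper, we fix a good grid $X$. All estimates are uniform in the grid.

\subsection{The distribution of Frobenius elements}
The following is the theorem of Thorner and Zaman \cite[Theorems 1.1 and 1.4]{TZ}, with the exceptional character identified by Stark \cite[Theorem 3]{Stark}.

\begin{thm}
\label{thm:cheb}
There are absolute $c,C>0$ with the following property. Take $L/F$ Galois with group $G$, with $d=[L:\QQ]>1$, and set $D_L=\log(|\operatorname{disc}L|\,d^d)$. Then $\zeta_L$ has at most one zero $\beta$ in $[1-c/D_L,1)$, counted with multiplicity. If it exists, it is a zero of $L(s,\chi_1)$ for a character $\chi_1\colon G\to\pm1$. For $\log Y\ge CD_L$, the number of primes of norm at most $Y$ with Frobenius in a given conjugacy class $\mathcal C$ is
\[\frac{\#\mathcal C}{\#G}\Big(\Li(Y)-\chi_1(\mathcal C)\Li(Y^\beta)+O\Big(\Li(Y)\big(e^{-c\log Y/D_L}+e^{-c\sqrt{\log Y/d}}\big)\Big)\Big),\]
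where the second term is omitted if $\beta$ does not exist.
\end{thm}

In particular, $1/\#X_s$ is negligible. For $b\in S$, call a Galois extension $L/F$ containing $K$ \emph{$b$-small} if $[L:K]\le e^{w/10}$ and if $L/F$ ramifies at no more than $n$ primes outside $\V$, each with $\log\log\Nm p\le\eta_b-w+1$.

\begin{prop}
\label{prop:cheb}
For each $b\in S$, there is a set $Z_b$ of at most $n$ primes with the following property. Take $L$ to be $b$-small. Choose $p$ uniformly from $X_b$, and choose $y\in\Gal(L/F)$ uniformly among the Frobenius elements at $p$ that lie over $\sigma_b$. Then there are $\vartheta\in[0,1]$ and a character $\chi_1\colon\Gal(L/F)\to\pm1$, unramified outside $\V\cup Z_b$, such that
\[\Pr(y=g)-\frac{1-\vartheta\chi_1(g)}{[L:K]}\]
is negligible for every $g$ over $\sigma_b$.
\end{prop}
\begin{proof}
The bound $\log|\operatorname{disc}L|\le d\sum\log(dp)$, with the sum over the ramified rational primes \cite[Section 1]{Serre}, gives $D_L\le D:=e^{\eta_b-w/2}$. Apply Theorem \ref{thm:cheb} to $L$ and to $K$ at both ends of the cell. The relative errors are negligible, as is the effect of any zero of the fixed function $\zeta_K$ or $\zeta_F$. This gives the formula with $0\le\vartheta\le Y_b^{\beta-1}$.

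Fix a small $c'>0$. Unless $\beta>1-c'/D$ and $\chi_1\ne1$, we may replace $\vartheta$ by $0$ and $\chi_1$ by $1$. As $L$ varies, at most one character $\chi_1$ of $G_F$ satisfies these two conditions. Indeed, two such characters would cut out a biquadratic extension $L'/F$ with $D_{L'}\ll D$ whose zeta function has two zeros greater than $1-c'/D$. We take $Z_b$ to be the set of primes outside $\V$ where this character ramifies.
\end{proof}

\section{Random presentations}
\label{sec:pres}

\subsection{Frames and lifts}
\begin{defn}
Take $\Pi=\bigcup_sX_s$. A \emph{frame} at $p\in X_s$ is a pair $(t_p,y_p)$ in a decomposition group at $p$, where $t_p$ generates tame inertia and satisfies $\chi_p(t_p)=\xi$, and where $y_p$ is a Frobenius element over $\sigma_s$. We write $\lambda_p$ for $\lambda_{t_p}$. A \emph{random frame} is the conjugate of a fixed frame by a Haar-random element of the preimage in $G_F$ of the centralizer of $\sigma_s$. We choose independent random frames at all $p\in\Pi$.

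For $B\in\{N[\omega],N^\vee[\omega],\mu_\ell\}$, evaluation at $t_p$ maps $Z^1(G_{\V\cup\{p\}},B)$ onto $B^{\sigma_s}$, by (D1) and the choice of $\V$. Fix a complement to the kernel $Z^1(G_\V,B)$ before choosing frames. For $m\in B^{\sigma_s}$, take $\phi_{p,m}$ to be the cocycle in this complement with $\phi_{p,m}(t_p)=m$. We extend this notation to direct sums.
\end{defn}

Take $\cG$ to be the Galois group over $F$ of the maximal pro-$\ell$ extension of $K$ unramified outside $\V_1\cup\Pi$. The Galois action on each $N^{\chi_x}$ and $(N^\vee)^{\chi_x}$ factors through $\cG$, as does every cocycle in these modules that is unramified outside $\V_1\cup\Pi$.

By class field theory, the maximal elementary abelian $\ell$-extension of $K$ unramified outside a set $\Sigma\supseteq\V$ has rank $O(\#\Sigma)$. Fix a set $\sA\subset\cG$ of size $O(w^2)$ consisting of lifts of generators of its Galois group for $\Sigma=\V_1$ and lifts of the elements of $\Gal(K/F)$. By the Frattini argument, $\sA$ and the $t_p$ generate $\cG$ topologically.

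\begin{defn}
Take $\cF$ to be the free profinite group on $\sA$ and the symbols $t_p$ with $p\in\Pi$, and take $\cR$ to be the kernel of $\cF\to\cG$. Given the frames, choose independent Haar-random \emph{lifts} $\tilde y_p\in\cF$ of the $y_p$. Then $\cR$ contains the tame relations
\[\rho_p=\tilde y_p\,t_p\,\tilde y_p^{-1}\,t_p^{-\Nm p}.\]
\end{defn}

Although $\Pi$ is enormous, very few other relations matter.

\begin{prop}
\label{prop:relations}
For any frames and lifts, there is a set $\cR_0\subset\cR$ of size $O(w^2)$ such that, for all $x\in X$, a cocycle from $\cF$ to $N^{\chi_x}$ or $(N^\vee)^{\chi_x}$ factors through $\cG$ if and only if it vanishes on $\cR_0$ and on all the $\rho_p$.
\end{prop}
\begin{proof}
Take $B=N[\omega]\oplus N^\vee[\omega]$, and take $\mathcal E$ to be the space of continuous equivariant homomorphisms $h\colon\cR\to B$ that kill every $\rho_p$. We claim that $\dim\mathcal E=O(w^2)$. Consider the exact sequence
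\[Z^1(\cF,B)\to\Hom_{\cG}(\cR,B)\to H^2(\cG,B).\]
The second map sends $h$, up to sign, to the class of the extension of $\cG$ obtained by pushing out $\cF$ along $h$. If $h\in\mathcal E$, the images of $t_p$ and $\tilde y_p$ in this extension satisfy the tame relation. This relation presents the tame quotient of $G_p$ \cite[(7.5.3)]{NSW}, so the class vanishes in $H^2(G_p,B)$ for all $p\in\Pi$. Inflation from $\cG$ to $G_{\V_1\cup\Pi}$ is injective on $H^2$, as the kernel of this quotient map has no nontrivial $\ell$-quotient. By \eqref{eq:sha}, the image of $\mathcal E$ thus embeds in $\bigoplus_{v\in\V_1}H^2(G_v,B)$, which has dimension $O(w^2)$.

If $h\in\mathcal E$ is the restriction of a cocycle $\phi$, then $\phi(\rho_p)=0$ says that $y_p$ fixes $\phi(t_p)$. Subtracting $\sum_p\phi_{p,\phi(t_p)}$ does not change $h$ and leaves a cocycle determined by its values on $\sA$. This proves the claim.

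Choose $\cR_0$ of size at most $\dim\mathcal E$ so that no nonzero element of $\mathcal E$ vanishes on it. A cocycle vanishing on $\cR_0$ and the $\rho_p$ restricts to an equivariant homomorphism $h$ on $\cR$. If $h$ were nonzero, some $\omega^ih$ would be a nonzero element of $\mathcal E$ vanishing on $\cR_0$.
\end{proof}

\subsection{Boxes}
\begin{defn}
A function from $X$ to an abelian group has \emph{degree at most $j$} if it is a sum of functions that each depend on at most $j$ coordinates. A tuple of such functions again has degree at most $j$. A function of one coordinate with values in a finite set is regarded as a function of degree at most $1$ by identifying this set with a cyclic group.

Given $J\subset S$, a \emph{box} is a tuple $\bx=(x_s,x_s')_{s\in J}$ with $x_s,x_s'\in X_s$. It is \emph{proper} if $x_s\ne x_s'$ for all $s$; a negligible proportion of boxes are improper. We write $\Delta_\bx f$ for the alternating sum of $f$ over the $2^{\#J}$ corners of the box, with sign $+$ at $(x_s)_s$. It is a function of the coordinates outside $J$.
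\end{defn}

The next result is the usual box norm argument; see for example \cite{Gow}. It holds on any product of finite sets.

\begin{prop}
\label{prop:CS}
Take $J\subset S$ of size $j\ge1$ and $b\notin J$. Suppose $D\colon X\to U$ has degree at most $j$, with $U$ finite. For any $f\colon X\to\QQ/\Z$ and any $\Omega\colon U\to\mathbb C$ bounded by $1$,
\[\big|\EE_x\,\Omega(D(x))\,e(f(x))\big|\le\#U\cdot\Big(\EE\,\big|\EE_{x_b}e(\Delta_\bx f)\big|\Big)^{1/2^j},\]
where the outer average is over the boxes and the coordinates outside $J\cup\{b\}$.
\end{prop}
\begin{proof}
Expanding $\Omega$ in characters, it suffices to bound $\EE\,e(f+g)$ for $g$ of degree at most $j$. Write $g=g_J+\sum_{s\in J}g_s$, where $g_J$ depends only on the coordinates in $J$ and $g_s$ does not depend on $x_s$. Applying the Cauchy--Schwarz inequality once for each $s\in J$ doubles the variable $x_s$ and removes $g_s$. This gives $|\EE\,e(f+g)|^{2^j}\le\EE\,e(\Delta_\bx f+\Delta_\bx g_J)$. The term $\Delta_\bx g_J$ does not depend on $x_b$.
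\end{proof}

Take $\cF_\bx$ to be the quotient of $\cF$ obtained by killing the $t_p$ with $p$ outside the box $\bx$. The following proposition is the reason for choosing the lifts at random.

\begin{prop}
\label{prop:osc}
Take $a\in J\subset S$ and $b\in S$ with $\#J\le w$ and $\eta_s<\eta_b-w$ for all $s\in J$. Suppose each proper box has a function $\Phi_\bx\colon\cF_\bx\to\QQ/\Z$, determined by the frames at the primes of the box, such that
\begin{enumerate}
\item $\Phi_\bx$ factors through a quotient of order at most $e^{w/10}$; and
\item for some $z$ in the normal closure of $t_{x_a}$, the difference $\Phi_\bx(z\gamma)-\Phi_\bx(\gamma)$ is a constant of order $\ell$.
\end{enumerate}
Then $\EE_\bx|\EE_{p\in X_b}e(\Phi_\bx(\tilde y_p))|$ has negligible expectation over the frames and lifts.
\end{prop}
\begin{proof}
We may fix a proper box with $x_a\notin Z_b$ and fix the frames at its primes. Take $\bar\cF$ to be the smallest quotient of $\cF_\bx$ through which $\Phi_\bx$ and the map to $\Gal(K/F)$ both factor. The quotient of $\bar\cF$ by the image of $\cR$ is the Galois group of a $b$-small extension $L/F$. The image of $\cR$ in $\cF_\bx$ is the kernel of the map to the largest quotient of $\cG$ unramified outside $\V_1$ and the box. So $L$ and the map $\bar\cF\to\Gal(L/F)$ do not depend on the other frames.

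For $g\in\Gal(L/F)$, take $h(g)$ to be the average of $e(\Phi_\bx)$ over the fiber of $\bar\cF$ above $g$. The variables $e(\Phi_\bx(\tilde y_p))$ with $p\in X_b$ are independent, so their average has variance at most $1/\#X_b$. Its mean is $\EE\,h(y)$, with $y$ as in Proposition \ref{prop:cheb}. Multiplication by $z$ multiplies $h$ by a nontrivial $\ell^{\text{th}}$ root of unity. It preserves both the fiber over $\sigma_b$ and the character $\chi_1$, since $K$ and $\chi_1$ are unramified at $x_a$. So the sum of $h(g)(1-\vartheta\chi_1(g))$ over this fiber is zero, and the mean is negligible.
\end{proof}

We will apply this to $\exp(n^{O(1)})$ families $(\Phi_\bx)_\bx$. By Markov's inequality, all the corresponding averages are negligible outside a set of frames and lifts of negligible probability. We say that such a statement holds for \emph{almost all choices}.

\section{Ignorable sums}
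\label{sec:ign}

\subsection{Sums for the fixed point Selmer group}
\begin{notat}
A \emph{short sum} is a direct sum $\cN$ of copies of $N$ and $N^\vee$ such that $M=\cN[\omega]$ has order at most $w$. In the alternating case, all summands are taken to be $N$. Take
\[\sM=H^1(G_{\V_1},M)\oplus\bigoplus_{s}M^{\sigma_s},\qquad\sR=\bigoplus_s(M^\vee)^{\sigma_s}.\]
For $x\in X$, the map sending $m=(\phi_0,(m_s)_s)$ to $\phi=\phi_0+\sum_s\phi_{x_s,m_s}$ identifies $\sM$ with the classes unramified outside $\V_1$ and the $x_s$. For $r\in\sR$, take
\begin{equation}
\label{eq:Xi}
\Xi_x(m,r)=\sum_s\lambda_{x_s}\Big(r_s\cdot\big(\phi(y_{x_s})-\bar\chi_x(y_{x_s})m_s-\delta_{\sigma_s}m_s\big)\Big).
\end{equation}
By \eqref{eq:delta}, the average of $e(\Xi_x(m,r))$ over the $r$ supported on $S'\subseteq S$ is $1$ if $\phi$ satisfies the local condition at $x_s$ for all $s\in S'$, and is $0$ otherwise.

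Two far indices $a,b$ are \emph{linked} for $(m,r)$ if
\begin{equation}
\label{eq:linked}
(r_b-\tau r_a)\cdot(m_b-\tau m_a)\ne0\quad\text{for some }\tau\in G_F.
\end{equation}
\end{notat}

\begin{prop}
\label{prop:bilinear}
The following holds for almost all choices. Suppose $a$ and $b$ are linked for $(m,r)$, and fix the other coordinates of $x$. If $D\colon X_a\times X_b\to U$ has degree at most $1$, with $\#U\le e^n$, and if $|\Omega|\le1$, then $\EE_{x_a,x_b}\,\Omega(D)\,e(\Xi_x(m,r))$ is negligible.
\end{prop}
\begin{proof}
The condition \eqref{eq:linked} is symmetric, so we may assume $\eta_a<\eta_b$. Write $p=x_a$ and $p'=x_b$. Up to a function of degree at most $1$, the phase is
\[\lambda_{p'}\big(r_b\cdot\phi_{p,m_a}(y_{p'})-\bar\chi_p(y_{p'})\,r_b\cdot m_b\big)+\lambda_p\big(r_a\cdot\phi_{p',m_b}(y_p)-\bar\chi_{p'}(y_p)\,r_a\cdot m_a\big).\]
Apply reciprocity and \eqref{eq:tame} to $\phi_{p',m_b}\cup\phi_{p,r_a}$ and to $\bar\chi_{p'}\cup\phi_{p,r_a\cdot m_a}$. Up to a function of the restrictions of these four classes at $\V$, this turns the expression into $\lambda_{p'}(\Theta_p(y_{p'}))$, where
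\[\Theta_p=r_b\cdot\phi_{p,m_a}-(r_b\cdot m_b)\bar\chi_p+\phi_{p,r_a}\cdot m_b-\phi_{p,r_a\cdot m_a}.\]
Add the discarded function of degree at most $1$, these restrictions, and $\lambda_{p'}$ to $D$, and treat each value $\lambda$ of $\lambda_{p'}$ separately. By Proposition \ref{prop:CS} with $J=\{a\}$, it suffices to check the hypotheses of Proposition \ref{prop:osc} for $\Phi_\bx=\lambda\circ(\Theta_{x_a}-\Theta_{x_a'})$.

This function factors through a group of order $O(w^4)$. The element $z=\tau t_{x_a}\tau^{-1}$ acts trivially on all the modules involved. So left multiplication by $z$ fixes $\Theta_{x_a'}$ and adds
\[r_b\cdot\tau m_a-r_b\cdot m_b+\tau r_a\cdot m_b-\tau r_a\cdot\tau m_a\]
to $\Theta_{x_a}$. This is nonzero by \eqref{eq:linked}.
\end{proof}

\subsection{Sums for higher Selmer groups}
For $\bv\in N[\omega^j]^{\sA\sqcup S}$ and $x\in X$, take $\Psi_{x,\bv}\colon\cF\to N^{\chi_x}[\omega^j]$ to be the cocycle that sends $g\in\sA$ to $\bv(g)$, sends $t_{x_s}$ to $\bv(s)$, and kills the other $t_p$. We use the same notation for $N^\vee$.

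\begin{prop}
\label{prop:degree}
For fixed $\gamma\in\cF$, the function $x\mapsto\Psi_{x,\bv}(\gamma)$ has degree at most $j$. Consequently, $x\mapsto\Psi_{x,\bv}(\tilde y_{x_s})$ has degree at most $j+1$.
\end{prop}
\begin{proof}
By continuity, we may take $\gamma$ to be a finite word. The cocycle identity writes $\Psi_{x,\bv}(\gamma)$ as a sum over its letters $g^{\pm1}$ of terms $\pm\chi_x(\gamma')\gamma'\Psi_{x,\bv}(g)$, where $\gamma'$ is an initial segment of $\gamma$ acting on the untwisted module. Such a term is the sum over $I\subseteq S$ of
\begin{equation}
\label{eq:monomial}
\pm\chi_0(\gamma')\prod_{s\in I}\big(\chi_{x_s}(\gamma')-1\big)\cdot\gamma'\,\Psi_{x,\bv}(g).
\end{equation}
The product is divisible by $\omega^{\#I}$, so only the sets with $\#I<j$ contribute. The value $\Psi_{x,\bv}(g)$ depends on at most one coordinate.
\end{proof}

\begin{prop}
\label{prop:multilinear}
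The following holds for almost all choices. Take $1\le k\le\frac1{200}\log n$, a set $I\subset S^-$ of size $k$, and indices $a\in S^-\setminus I$ and $b\in S^+$. Take $\bv_1,\dots,\bv_h\in N[\omega^{k+1}]^{\sA\sqcup S}$ and homomorphisms $\Lambda_{i,s}\colon N[\omega^{k+1}]\to\QQ/\Z$. Suppose that
\begin{enumerate}
\item $\Lambda_{i,s}=0$ if $s\in I\cup\{a\}$, and $\Lambda_{i,b}=0$ if $i>1$; and
\item $\omega^k\bv_1(s)=0$ for $s\in I$, and $\Lambda_{1,b}(\omega^k\bv_1(a))\ne0$.
\end{enumerate}
Set $f(x)=\sum_{i,s}\Lambda_{i,s}(\Psi_{x,\bv_i}(\tilde y_{x_s}))$. If $D\colon X\to U$ has degree at most $k+1$, with $\#U\le\exp(n^3)$, and if $|\Omega|\le1$, then $\EE_x\,\Omega(D(x))\,e(f(x))$ is negligible.
\end{prop}
\begin{proof}
Take $J=I\cup\{a\}$. For fixed $\gamma$, Proposition \ref{prop:degree} shows that $\Delta_\bx\Psi_{x,\bv_i}(\gamma)$ does not depend on the coordinates outside $J$. So, by (1), the only summand of $\Delta_\bx f$ that depends on $x_b$ is $\Phi_\bx(\tilde y_{x_b})$, where
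\[\Phi_\bx(\gamma)=\Lambda_{1,b}\big(\Delta_\bx\Psi_{x,\bv_1}(\gamma)\big).\]
As $2^{k+1}\le n$, Proposition \ref{prop:CS} reduces us to checking the hypotheses of Proposition \ref{prop:osc}.

A term \eqref{eq:monomial} survives $\Delta_\bx$ only if $g=t_p$ with $p\in X_s$ for some $s\in J$ and the product runs over $J\setminus\{s\}$. By (2), this forces $s=a$. The term lies in $N[\omega]$, so the factor $\chi_0(\gamma')$ has no effect. Hence $\Delta_\bx\Psi_{x,\bv_1}=\Delta_\bx\Psi'_x$, where $\Psi'_x$ is the cocycle in the twist of $N[\omega^{k+1}]$ by $\prod_{s\in J}\chi_{x_s}$ that sends $t_{x_a}$ to $\bv_1(a)$ and kills every other generator.

So $\Phi_\bx$ is a function on $\cF_\bx$ determined by the frames in the box. It factors through the image of $\cF_\bx$ in a product of $2^{k+1}$ copies of $N[\omega^{k+1}]\rtimes\Aut N[\omega^{k+1}]$, which has order $\exp(O(k2^k))\le e^{w/10}$.

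Write $I=\{s_1,\dots,s_k\}$, take $[g,g']=gg'g^{-1}g'^{-1}$, and set
\[z=[t_{x_{s_1}},[t_{x_{s_2}},\dots[t_{x_{s_k}},t_{x_a}]\dots]].\]
The $t_p$ act on each twist by scalars, so $z$ acts trivially. If the actions of $g$ and $g'$ commute, any cocycle $\Psi$ satisfies $\Psi([g,g'])=(g-1)\Psi(g')-(g'-1)\Psi(g)$. So, on a proper box, $\Psi'(z)$ equals $\omega^k\bv_1(a)$ at the corner $(x_s)_s$ and vanishes at the other corners. Thus $\Phi_\bx(z\gamma)-\Phi_\bx(\gamma)=\Lambda_{1,b}(\omega^k\bv_1(a))$, which has order $\ell$.
\end{proof}

We now fix frames and lifts for which Propositions \ref{prop:bilinear} and \ref{prop:multilinear} both hold. The Selmer ranks do not depend on this choice. From here on, probabilities refer to a uniformly random $x\in X$.

\section{Moments of fixed point Selmer groups}
\label{sec:moments}

\subsection{Tamagawa ratios in direct sums}
For a submodule $Q$ of $M=\cN[\omega]$, define $f_Q$ using $\cN$ in place of $N$, and take $f(Q)=\sum_sf_Q(\sigma_s)$. The exact sequence $0\to M/Q\to(\cN/Q)[\omega]\to Q\to0$ gives
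\begin{equation}
\label{eq:fQ}
f_Q(\sigma)=\dim M^\sigma-\dim(M/Q)^\sigma-\dim\ker\big(\delta_\sigma\colon Q^\sigma\to(M/Q)_\sigma\big).
\end{equation}

\begin{prop}
\label{prop:cofav}
A map between $N[\omega]$ and $N^\vee[\omega]$ that commutes with the connecting maps is zero in the non-self-dual case. An endomorphism of either module that commutes with the connecting maps is a scalar.

For $Q\subseteq M$, we have $f(Q)\ge0$. If $Q\ne M$ and $f(Q)<n^{1/3}$, then $Q$ is killed by a nonzero linear combination of the projections to $N[\omega]$, or of the projections to $N^\vee[\omega]$.
\end{prop}
\begin{proof}
For $Q\subseteq N[\omega]$, the module $(N^\vee/Q^\perp)[\omega]$ is Cartier dual to $(N/Q)[\omega]$. So $f_{Q^\perp}=f_Q$, and condition (4) of Definition \ref{def:grid} also holds for $N^\vee$. If $\pi$ is the projection onto some of the summands of $\cN$, left exactness of invariants gives
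\begin{equation}
\label{eq:super}
f(Q)\ge f(Q\cap\ker\pi)+f(\pi Q).
\end{equation}
So $f(Q)\ge0$ by induction. If $Q$ is the graph of a map $\beta$ from some of the summands to the others, \eqref{eq:fQ} shows that $f_Q(\sigma)$ is the rank of $\delta_\sigma\beta-\beta\delta_\sigma$.

Suppose $\beta$ is a nonzero map between two of the modules $N[\omega]$, $N^\vee[\omega]$ that commutes with the connecting maps. Applying \eqref{eq:super} to its graph gives $f(\ker\beta)=f(\operatorname{im}\beta)=0$, so $\beta$ is an isomorphism. The first two claims then follow from our hypotheses, after inverting or transposing if necessary.

For the last claim, project to a minimal set of summands onto which $Q$ does not surject. This does not increase $f(Q)$. Now $Q$ surjects onto the sum of all summands but the last. It meets the last in a proper submodule, which is zero by \eqref{eq:super}. So $Q$ is the graph of a map $\beta$ to the last summand. Each class of $G_1$ occurs at least $cn$ times among the $\sigma_s$, so $f(Q)<n^{1/3}$ forces $\beta$ to commute with the connecting maps. The first two claims then describe its components.
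\end{proof}

\subsection{Rough bounds}
\begin{defn}
Given $m\in\sM$, an element of $M$ is \emph{popular} if it equals $m_s$ for more than $w^3$ indices. Take $E(m)$ to be the set of $s$ with $m_s$ not popular, so $\#E(m)\le w^4$. Take $Q(m)$ to be the submodule spanned by the differences $\tau z-\tau'z'$ with $z,z'$ popular and $\tau,\tau'\in G_F$.

We call $m$ \emph{rich} if each element of $M$ equals $m_s$ for more than $w^3$ indices in $S^-$ and more than $w^3$ indices in $S^+$. By Hoeffding's inequality for the indices with $\sigma_s=1$, all but a proportion $\exp(-n^{2/3})$ of $\sM$ is rich.
\end{defn}

For an $\FF_\ell[\Gal(K/F)]$-module $B$ and $\Sigma\supseteq\V$, inflation--restriction gives $\#H^1(G_\Sigma,B)\le(\#B)^{O(\#\Sigma)}$. In particular, $\#\sM/\#\sR\le\exp(w^3)$.

\begin{prop}
\label{prop:unlinked}
Fix $m$ and a set of indices $S'\supseteq S\setminus E(m)$. The number of $r\in\sR$ supported on $S'$ for which no two indices of $S'$ are linked is at most $w^w\prod_{s\in S'}\#(M/Q(m))^{\sigma_s}$.

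If $m$ is rich and $S'=S$, each such $r$ has the form $r_s=\Gamma m_s+r_0$, where $r_0\in H^0(G_F,M^\vee)$ and $\Gamma\colon M\to M^\vee$ is linear, equivariant, and alternating.
\end{prop}
\begin{proof}
Consider the quadratic form $\mathsf q(z,z^*)=z^*\cdot z$ on $M\oplus M^\vee$. For each popular $z$, there is some $\mathbf r(z)\in M^\vee$ with $(m_s,r_s)=(z,\mathbf r(z))$ for more than $w^2$ indices. There are at most $w^w$ possibilities for the function $\mathbf r$. Every index is far from one of these indices, so
\[\mathsf q\big((m_s,r_s)-\tau(z,\mathbf r(z))\big)=0\quad\text{for all }s\in S',\ \tau\in G_F,\text{ and popular }z.\]
Subtracting two of these equations shows that $\mathbf r$ and $m_s$ determine the restriction of $r_s$ to $Q(m)$. As $\#(Q^\perp)^{\sigma_s}=\#(M/Q)^{\sigma_s}$, the first claim follows.

If $m$ is rich, we find $r_s=\mathbf r(m_s)$ for all $s$. Take $Z$ to be the union of the $G_F$-conjugates of the graph of $\mathbf r$. The form $\mathsf q$ vanishes on all differences of elements of $Z$, so $Z$ lies in a coset of a totally singular subspace. Such a subspace has at most $\#M$ elements. So the graph, the set $Z$, and this coset all coincide, which is the second claim.
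\end{proof}

Call $x$ \emph{generic} if the following hold.
\begin{itemize}
\item[(a)] Each nonzero class in $\Sel^\omega N^{\chi_x}$ or $\Sel^\omega(N^\vee)^{\chi_x}$ ramifies at more than $w^4$ of the $x_s$.
\item[(b)] For every short sum, a Selmer element $m\in\sM$ is rich if and only if its components are linearly independent in $V_1$ and in $V_1^\vee$.
\end{itemize}

\begin{prop}
\label{prop:generic}
For each short sum, $\EE\,\#\Sel^\omega\cN^{\chi_x}\le\exp(w^6)$. A point $x$ is generic with probability at least $1-\exp(-n^{1/4})$.
\end{prop}
\begin{proof}
We first show that, for $f_0\ge0$,
\begin{equation}
\label{eq:rough}
\EE\,\#\{m\text{ Selmer}:f(Q(m))\ge f_0\}\le\exp(w^5)\,\ell^{-f_0}
\end{equation}
up to a negligible error. Fix $\phi_0$, the set of popular values, the set $E=E(m)$, and the $m_s$ for $s\in E$. This can be done in $\exp(O(w^4\log n))$ ways, and it fixes $Q=Q(m)$. Condition on the $x_s$ with $s\in E$.

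The popular values have a common image $\bar m\in H^0(G_F,M/Q)$. The class $\theta=\phi-\bar\chi_x\bar m$ in $H^1(G_F,M/Q)$ is unramified outside $\V_1$ and the $x_s$ with $s\in E$. So it lies in a fixed set of size $\exp(O(w^4\log n))$. If $m$ is Selmer, then
\begin{equation}
\label{eq:necessary}
\delta_{\sigma_s}m_s=\theta(y_{x_s})\ \text{ in }(M/Q)_{\sigma_s}\quad\text{for all }s\notin E.
\end{equation}
For each fixed $\theta$ in this set, we count the $m$ that satisfy \eqref{eq:necessary} and the local conditions at the $x_s$ with $s\notin E$. We detect the latter by averaging $e(\Xi_x(m,r))$ over the $r$ supported off $E$. Each condition in \eqref{eq:necessary} involves a single coordinate of $x$, so Proposition \ref{prop:bilinear} disposes of the terms with linked indices outside $E$. We bound the other terms trivially. For any $x$, the $m_s$ over $\bar m$ that satisfy \eqref{eq:necessary} lie in one coset of the kernel in \eqref{eq:fQ}. By Proposition \ref{prop:unlinked}, the count is thus at most
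\[w^w\prod_{s\notin E}\frac{\#(M/Q)^{\sigma_s}\cdot\#\ker\big(Q^{\sigma_s}\to(M/Q)_{\sigma_s}\big)}{\#M^{\sigma_s}}\le w^{w+w^4}\ell^{-f(Q)}.\]
This proves \eqref{eq:rough}, and the case $f_0=0$ gives the first claim.

For (a), take $M=N[\omega]$ or $N^\vee[\omega]$. At most $\exp(w^5)$ elements $m$ have $w^4$ or fewer nonzero $m_s$. So it suffices to show that each such $m\ne0$ is Selmer with probability $O(e^{-cn})$.

Suppose first that $m_a\ne0$ for some $a$. Take $S'$ to be the set of $s$ far from $a$ with $\sigma_s=1$ and $m_s=0$. For $r$ supported on $S'$, an index $s\in S'$ is linked to $a$ unless $r_s\cdot m_a=0$. So the probability is at most $\ell^{-\#S'}$ up to a negligible error.

Otherwise $\phi=\phi_0$, and this class is Selmer only if it vanishes at every $x_s$. If $\phi_0$ is trivial on $G_K$, being Selmer would make it universal, since the $\sigma_s$ meet every class of $G_1$. If not, it cuts out an extension $L\ne K$ that is $b$-small for all $b\in S^+$, and each $x_b$ with $\sigma_b=1$ must split completely in $L$. Since $\vartheta\chi_1(1)\ge0$, Proposition \ref{prop:cheb} shows that each of these independent events with $b\in S^+$ has probability at most $2/3$. So (a) fails with probability $O(e^{-cn})$.

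For (b), Propositions \ref{prop:bilinear} and \ref{prop:unlinked} show that an element $m$ with $Q(m)=M$ is Selmer with probability $O(w^w/\#\sR)$. So, outside probability $\exp(-n^{1/2})$, every Selmer element with $Q(m)=M$ is rich. By \eqref{eq:rough}, outside probability $\exp(-cn^{1/3})$, every Selmer element has $f(Q(m))<n^{1/3}$. Assume that these statements hold for all short sums and that (a) holds.

If $m$ is Selmer and not rich, Proposition \ref{prop:cofav} gives a nonzero combination $\pi$ of projections that kills $Q(m)$. The $\pi m_s$ with $s\notin E(m)$ then share a $G_F$-invariant value $m_0$. The Selmer class $\pi\phi-\delta_{\chi_x}m_0$ ramifies at no more than $w^4$ of the $x_s$, so it is zero and the components are dependent. Conversely, if some $\pi\phi$ is a torsion class, then $\pi m_s$ is constant and $m$ is not rich.
\end{proof}

\subsection{Moment calculations}
Take $A$ to be the largest integer with $(\#N[\omega])^{2A}\le w$, so $A\asymp\log n$. Take $\mathfrak m_j=\ell^{ju}$ in the non-self-dual case and $\mathfrak m_j=2^{j(j+1)/2}$ in the alternating case. We write $r_{\omega^k}$ for $r_{\omega^k}(N^{\chi_x})$.

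\begin{prop}
\label{prop:moments}
For $j\le A$, we have $\EE\prod_{i=0}^{j-1}(\ell^{r_\omega}-\ell^i)=\mathfrak m_j+O(\exp(-n^{1/5}))$.
\end{prop}
\begin{proof}
Take $\cN=N^{\oplus j}$. For generic $x$, the number of rich Selmer elements is $\#H^0(G_F,M)$ times the product in the statement. By Proposition \ref{prop:generic} for $N^{\oplus2j}$ and the Cauchy--Schwarz inequality, the other $x$ contribute $O(\exp(-cn^{1/4}))$ to the mean of either quantity.

Take $\sM_x\subseteq\sM$ to be the subspace cut out by the local conditions at $\V_1$. Whether a given $m$ lies in $\sM_x$ is decided by the restrictions of $\phi$ and $\chi_x$ at $\V_1$, which have degree at most $1$ in $x$. By Propositions \ref{prop:bilinear} and \ref{prop:unlinked}, the mean number of rich Selmer elements is
\begin{equation}
\label{eq:mainterm}
\sum_{\Gamma,r_0}\EE_x\,\frac1{\#\sR}\sum_{m\in\sM_x}e\big(\Xi_x(m,(\Gamma m_s+r_0)_s)\big)+O(\exp(-n^{1/2})).
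\end{equation}
Here we have restored the $m$ that are not rich, using that there are at most $w^w$ pairs $(\Gamma,r_0)$.

Fix $x$, and write $\delta$ for $\delta_{\chi_x}$ and $\langle\,,\,\rangle_s$ for the pairing at $x_s$. By \eqref{eq:tame}, the phase in \eqref{eq:mainterm} is $\sum_s\langle\phi-\delta m_s,\Gamma\phi+\delta r_0\rangle_s$. The class $\delta r_0$ lies in the dual Selmer group, so it is orthogonal to each $\delta m_s$ and to $\phi$ at the other places. By reciprocity it contributes nothing. What remains is a quadratic form in $m$. Since $\langle\phi-\delta m_s,\Gamma(\phi'-\delta m'_s)\rangle_s=0$ and the forms $\langle\,\cdot\,,\Gamma\,\cdot\,\rangle_s$ are symmetric, its polar form is
\begin{equation}
\label{eq:polar}
\sum_s\langle\phi,\Gamma\phi'\rangle_s-\sum_s\langle\delta m_s,\Gamma\delta m'_s\rangle_s.
\end{equation}
By reciprocity, the first sum may be replaced by a sum over $\V_1$, so it has rank $O(w^3)$. The $s^{\text{th}}$ term of the second sum vanishes identically only if $\Gamma$ commutes with $\delta_{\sigma_s}$. As $\sM_x$ has codimension $O(w^3)$, the form \eqref{eq:polar} has rank at least $cn$ on $\sM_x$ unless $\Gamma$ commutes with the connecting maps. A quadratic Gauss sum whose polar form has rank $i$ is at most $\ell^{-i/2}$ times its trivial bound, so these $\Gamma$ contribute $O(e^{-cn})$.

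Now suppose $\Gamma$ commutes with the connecting maps. By Proposition \ref{prop:cofav}, it is zero in the non-self-dual case. In the alternating case, it is given by an arbitrary symmetric $j\times j$ matrix $(\Gamma_{ii'})$ over $\FF_2$. The phase is then $\sum\Gamma_{ii'}\mathsf b(\phi_i,\phi_{i'})$, where the $\phi_i$ are the components of $\phi$ and $\mathsf b(\psi,\psi')=\sum_s\langle\psi-\delta\psi(t_{x_s}),\psi'\rangle_s$. Since $\bq_{x_s}$ vanishes on both the local conditions and the unramified classes, Proposition \ref{prop:alt} gives $\mathsf b(\psi,\psi)=\sum_s\bq_{x_s}(\psi)=0$ for $\psi$ in the span of the $\phi_i$. So the phase vanishes.

Finally, for generic $x$, no nonzero dual Selmer class vanishes at every $x_s$. So (D3) gives
\[\#\sM_x/\#\sR=\ell^{ju}\cdot\#H^0(G_F,M)/\#H^0(G_F,M^\vee).\]
For the other $x$, this ratio is at most $\exp(w^3)$. So \eqref{eq:mainterm} equals $\#H^0(G_F,M)\,\mathfrak m_j$ within the stated error.
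\end{proof}

\subsection{From moments to ranks}
In the non-self-dual case, take $d=1$, $b_0=0$, and $P_X(j)=P(j\,|\,\infty)$. In the alternating case, $r_\omega$ has a constant parity $b_0\in\{0,1\}$ on $X$ by Proposition \ref{prop:alt}, and we take $d=2$ and $P_X(j)=\lim_iP(j\,|\,2i+b_0)$.

\begin{prop}
\label{prop:first}
We have $\sum_j|\Pr(r_\omega=j)-P_X(j)|\ll n^{-c}$.
\end{prop}
\begin{proof}
A random matrix with $i$ columns kills $j$ given independent vectors with probability $\ell^{-ij}\mathfrak m_j$, in both of our models. The number of independent $j$-tuples is asymptotic to $\ell^{ij}$. So, for all large $i\equiv b_0\bmod d$, the dimension of the kernel satisfies the estimate of Proposition \ref{prop:moments}. It suffices to show that any two random variables $r$ in $b_0+d\Z_{\ge0}$ that satisfy this estimate are within $O(n^{-c})$ in total variation.

Take $Z=\ell^r$. Sorting the linear maps $\FF_\ell^h\to\FF_\ell^r$ by their kernels gives $Z^h=\sum_j\binom hj_\ell\prod_{i<j}(Z-\ell^i)$, where the Gaussian binomial coefficient is at most $4\ell^{j(h-j)}$. So the estimate determines $\EE\,Z^h$ for $h\le A$ up to $O(\exp(-n^{1/6}))$. It also gives $\EE\,Z\ll1$ and $\EE\,Z^A\le\ell^{dA^2/4+O(A)}$.

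Take $z_i=\ell^{b_0+di}$. For $j<A$, take $p_j$ to be the polynomial of degree $A-1$ that is $1$ at $z_j$ and $0$ at the other $z_i$ with $i<A$. Its denominator satisfies $\prod_{i\ne j}|z_j-z_i|\ge\frac1{16}z_1\cdots z_{A-1}$. So $|p_j(z)|\le16z^A\ell^{-dA(A-1)/2}$ for $z\ge z_A$, and
\[\big|\Pr(Z=z_j)-\EE\,p_j(Z)\big|\le\ell^{-A^2/4+O(A)}.\]
The coefficients of $p_j$ are $\ell^{O(A^2)}$, so the moments determine $\Pr(Z=z_j)$ up to $O(1/n)$. The remaining values have total probability $O(\ell^{-A})$ by Markov's inequality.
\end{proof}

\section{Finding the distribution of higher Selmer ranks}
\label{sec:higher}

\subsection{The data of low degree}
Fix $k$ with $1\le k\le\frac1{200}\log n$. Take $\mathscr W\subset\cF$ to consist of $\sA$, the set $\cR_0$ of Proposition \ref{prop:relations}, and lifts of topological generators for the image of each $G_v$ with $v\in\V_1$. We may take $\#\mathscr W=O(w^2)$.

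\begin{defn}
Take $D_k(x)$ to be the tuple that records the following, for both $N$ and $N^\vee$:
\begin{itemize}
\item the homomorphisms $\bv\mapsto\Psi_{x,\bv}(\gamma)$ on $N[\omega^{k+1}]^{\sA\sqcup S}$, for $\gamma\in\mathscr W$;
\item the homomorphisms $\bv\mapsto\Psi_{x,\bv}(\tilde y_{x_s})$ on $N[\omega^k]^{\sA\sqcup S}$, for $s\in S$;
\item the values of $\chi_x$ on $\mathscr W$ and at the $y_{x_s}$; and
\item the maps $\lambda_{x_s}$ and the actions of the $y_{x_s}$ on $N[\omega^{k+2}]$.
\end{itemize}
By Proposition \ref{prop:degree}, $D_k$ has degree at most $k+1$. It takes values in a group of order $\exp(O(kn^2))$.
\end{defn}

\begin{prop}
\label{prop:fiber}
On each fiber of $D_k$, the parameters $\bv$ identify the spaces $V_j$ and $V_j^\vee$ with fixed spaces for $j\le k$. Given $\phi\in V_k$ and $\psi\in V_k^\vee$, there are $\bv\in N[\omega^{k+1}]^{\sA\sqcup S}$ and $\bv'\in N^\vee[\omega]^{\sA\sqcup S}$ such that $\omega^k\bv$ represents $\phi$, $\bv'$ represents $\psi$, and
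\[C_k(\phi,\psi)-\sum_s\Lambda_s\big(\Psi_{x,\bv}(\tilde y_{x_s})\big)\]
is constant on the fiber. Here $\Lambda_s\colon N[\omega^{k+1}]\to\QQ/\Z$ is any homomorphism that extends the map $m\mapsto\lambda_{x_s}(\bv'(s)\cdot m)$ on $N[\omega]$.
\end{prop}
\begin{proof}
Take $\Sigma=\V_1\cup\{x_s\}_s$, and write $g_s$ for the operator $\chi_x(y_{x_s})y_{x_s}-1$ on $N[\omega^{k+2}]$. This operator is constant on the fiber. The cocycles on $G_\Sigma$ are exactly the $\Psi_{x,\bv}$ that factor through $\cG$. Every $\Psi_{x,\bv}$ kills $\rho_p$ if $p$ is not one of the $x_s$. For $p=x_s$, we have $\xi^{\Nm p}=\xi$ and $1+\xi+\dots+\xi^{\Nm p-1}=1$. So it kills $\rho_p$ exactly when
\begin{equation}
\label{eq:tamerel}
g_s\bv(s)=\omega\Psi_{x,\bv}(\tilde y_{x_s})=\Psi_{x,\omega\bv}(\tilde y_{x_s}).
\end{equation}
Because of the factor $\omega$, this condition is decided by $D_k$ for all $\bv$ killed by $\omega^{k+1}$. By Proposition \ref{prop:relations}, the set of such $\bv$ that give cocycles on $G_\Sigma$ is constant on the fiber. So are the restrictions of $\chi_x$ and of these cocycles at $\V_1$.

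Such a cocycle satisfies the local condition at $x_s$ exactly when $\Psi_{x,\bv}(\tilde y_{x_s})=g_sv_s$ for some $v_s$ with $\omega v_s=\bv(s)$. This is decided by $D_k$ if $\omega^k\bv=0$. So the parameters of the Selmer cocycles of each level $j\le k$ are constant. The parameters of coboundaries and torsion classes are constant since $\sA\subseteq\mathscr W$. The same arguments apply to $N^\vee[\omega]$. This identifies $V_1,\dots,V_k$ and $V_1^\vee$ across the fiber.

For $j\le k$, we may now represent the lift $\tilde\phi$ of Proposition \ref{prop:CT} by the same $\bv\in N[\omega^{j+1}]^{\sA\sqcup S}$ throughout the fiber. Its pairing with $\Psi_{x,\bv'}$ has constant local terms at $\V_1$. Fix $v_s$ with $\omega v_s=\bv(s)$, and subtract the coboundary of $v_s$ from $\Psi_{x,\bv}$ on $G_{x_s}$. This leaves an unramified cocycle with value $\Psi_{x,\bv}(\tilde y_{x_s})-g_sv_s$ at $y_{x_s}$. By \eqref{eq:tamerel} it takes values in $N[\omega]$, so it may be used as $d_{x_s}$. By \eqref{eq:tame}, the local term at $x_s$ is
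\[\lambda_{x_s}\Big(\bv'(s)\cdot\big(\Psi_{x,\bv}(\tilde y_{x_s})-g_sv_s\big)\Big).\]
For $j<k$ this is constant on the fiber, so $V_2^\vee,\dots,V_k^\vee$ are constant. For $j=k$ it gives the stated formula.
\end{proof}

\subsection{Equidistribution of the pairings}
\begin{prop}
\label{prop:step}
Suppose a fiber $Y$ of $D_k$ contains a generic point at which $V_1$ and $V_1^\vee$ have dimension at most $A$. Then, for each $j$,
\[\Pr\big(x\in Y\text{ and }r_{\omega^{k+1}}=j\big)-P(j\,|\,r_{\omega^k})\Pr(x\in Y)\]
is negligible.
\end{prop}
\begin{proof}
On $Y$, the pairing $C_k$ lies in a fixed group of order at most $\ell^{A^2}$. This is the group of all pairings on $V_k\times V_k^\vee$ in the non-self-dual case, and the group of alternating pairings on $V_k$ in the alternating case. By \eqref{eq:u} and Proposition \ref{prop:CT}, we have $\dim V_k^\vee=\dim V_k-u$, and $r_{\omega^{k+1}}$ is the dimension of the left kernel of $C_k$. So it suffices to show that each nontrivial character of this group, evaluated at $C_k$ and multiplied by the indicator function of $Y$, has negligible mean.

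Such a character has the form $e(\sum_{i=1}^hC_k(\phi_i,\psi_i))$ with $h\ge1$. In the non-self-dual case, we may take the $\phi_i$ independent and the $\psi_i$ independent. In the alternating case, the normal form for an element of $\bigwedge^2V_k$ lets us take all $2h$ vectors independent. Choose parameters $\bv_i$ and $\bv_i'$ as in Proposition \ref{prop:fiber}. At the generic point, the tuple $(\phi_i,\psi_i)_i$ is rich. Its value at the index $s$ is $(\omega^k\bv_i(s),\bv_i'(s))_i$.

Choose $m\in N[\omega]$ and $r\in N^\vee[\omega]$ with $r\cdot m\ne0$. By richness, there are
\begin{itemize}
\item a set $I\subset S^-$ of $k$ indices at which this value is zero;
\item an index $a\in S^-$ at which its only nonzero entry is $\omega^k\bv_1(a)=m$; and
\item an index $b\in S^+$ at which its only nonzero entry is $\bv_1'(b)=r$.
\end{itemize}
In Proposition \ref{prop:fiber}, take the extension $\Lambda_{i,s}$ to be zero whenever $\bv_i'(s)=0$. On $Y$, the character is then a constant multiple of $e(f(x))$, with $f$ as in Proposition \ref{prop:multilinear}. That proposition, with $D=D_k$, gives the result.
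\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:generic} and \ref{prop:moments} and Markov's inequality, the fibers to which Proposition \ref{prop:step} does not apply have total probability $O(n^{-c})$. There are at most $\exp(n^3)$ fibers, and $r_\omega,\dots,r_{\omega^k}$ are constant on each. Take $k_1=\lfloor\frac1{200}\log n\rfloor$. Starting from Proposition \ref{prop:first} and inducting on $k$, we find that the law of $(r_\omega,\dots,r_{\omega^{k_1}})$ on $X$ is within $O(k_1n^{-c})$ in total variation of the first $k_1$ terms of the Markov chain with initial law $P_X$ and transition probabilities $P(j\,|\,i)$.

Call a rank \emph{terminal} if it equals $\max(u,0)$ in the non-self-dual case, or is at most $1$ in the alternating case. At a terminal rank the only possible pairing is zero, so both the chain and the sequence of Selmer ranks are constant from then on. A random matrix of either type has the largest possible rank with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. So the chain fails to be terminal at step $k_1$ with probability at most $(3/4)^{k_1-1}\ll n^{-c}$. The laws of the full sequences are therefore within $O(n^{-c})$, after decreasing $c$.

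Finally, we average over good grids using Proposition \ref{prop:gridding}. By that proposition and Proposition \ref{prop:alt}, the average of the $P_X$ is within $O(n^{-1/6})$ of $P(\,\cdot\,|\,\infty)$. Since $n=\log\log H$, the theorem follows.
\end{proof}

\end{document}
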